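\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\title{Polar parts and complete curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\let\le=\leqslant
\let\ge=\geqslant
\def\Ee{\mathcal{E}}
\def\Hh{\mathcal{H}}
\def\Ii{\mathcal{I}}
\def\Jj{\mathcal{J}}
\def\Ll{\mathcal{L}}
\def\Mm{\mathcal{M}}
\def\Oo{\mathcal{O}}
\def\Vv{\mathcal{V}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\Fp{\overline{\mathbb{F}}_p}
\def\vol{\mathop{\mathrm{vol}}}
\def\ord{\mathop{\mathrm{ord}}\nolimits}
\def\dv{\mathop{\mathrm{div}}}

\begin{document}

\begin{abstract}
We characterize the quasi-projective varieties defined over $\Fp$ in which any two geometric points lie on a complete irreducible curve. They are those on which every line bundle has a finite-dimensional space of sections. As an application we show that, in every positive characteristic, any finite set of smooth complete intersections of a quadric and a cubic in $\PP^3$ belongs to one complete family of such curves. This answers a question of Benoist in that case.
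\end{abstract}

\maketitle

\section{Introduction and Motivation}\label{sec.intro}

This paper is concerned with deciding when a quasi-projective variety $U$ contains enough complete curves to join its points. The question comes up whenever one looks for families of smooth objects over a complete base. We approach it through the \emph{polar parts} of sections along the boundary of $U$.

There is an evident necessary condition. If a point $x$ is joined to a generic point of $U$ by a complete curve, then a nonzero section of a line bundle $L$ cannot vanish to high order at $x$, and so
\begin{equation}\label{eq.finite}
\dim H^0(U,L)<\infty\quad\text{for every line bundle $L$ on $U$.}
\end{equation}
Suppose that $U=X-D$, with $X$ smooth and projective and $D$ a divisor. Then (\ref{eq.finite}) says that the local cohomology groups
\begin{equation*}
H^1_D(X,L)=H^0\bigl(X,\,L(\infty D)/L\bigr)
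\end{equation*}
are finite-dimensional. Equivalently, $D$ has numerical dimension zero in the sense of~\cite{N}. Informally, no multiple of $D$ moves, even with the help of a fixed twist.

Our main result, Theorem~\ref{thm.main}, is the converse for varieties defined over the algebraic closure of a finite field:

\begin{quote}
\emph{Let $U$ be a quasi-projective variety over $\Fp$ satisfying (\ref{eq.finite}), and let $K$ be any algebraically closed field containing $\Fp$. Then every finite subset of $U(K)$ lies on a complete irreducible curve in $U_K$.}
\end{quote}

\noindent There is no restriction on $p$, on the dimension, or on the singularities. The restriction on the field of definition is needed already for surfaces (\S\ref{sec.contr}).

Most of the work goes into a statement which holds over every algebraically closed field, Theorem~\ref{thm.neg}. It says that (\ref{eq.finite}) holds if and only if, after an alteration, there is an ample class $Q$ for which the intersection matrix
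\begin{equation*}
\bigl(D_i\cdot D_j\cdot Q^{n-2}\bigr)
\end{equation*}
of all the boundary components is negative definite. Here $n=\dim U$. Thus we never have to contract the boundary of $U$. It is enough to contract its trace on a well-chosen surface.

Our application is to space curves. Complete families of smooth curves in a fixed $\PP^3$ were studied by Chang and Ran~\cite{CR}. The first non-trivial families of non-planar curves, whose members have genus $2$, are due to Benoist~\cite{B2}. In \cite[Question 0.2]{B1} he asks whether the Hilbert scheme of smooth complete intersections of degrees $d_1<d_2$ in $\PP^N$ contains a complete curve, and he treats the degenerate cases $d_1=1$ and $N=1$. To our knowledge no example with $d_1\ge2$ and $N\ge3$ has been given in any characteristic. In Theorem~\ref{thm.ci} we settle the first such case,
\begin{equation*}
N=3,\qquad (d_1,d_2)=(2,3),
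\end{equation*}
in every positive characteristic. Complete curves exist, and can be made to pass through any prescribed finite set of points of the Hilbert scheme. We do not decide the question in characteristic zero, or for other degrees.

\section{Relation to the Theory of Contractions}\label{sec.contr}

To put our method in context, we recall how complete curves are usually found. If $U$ has a projective compactification whose boundary has codimension at least two, one intersects general hypersurfaces. This is how the Satake compactification gives complete curves in $M_g$ for $g\ge3$. When the boundary is a divisor $D$, one can try to contract it by running a minimal model program, which is the strategy proposed in~\cite{B1}. This requires a section ring to be finitely generated. In characteristic $p$, Keel's criterion~\cite{Ke} supplies further contractions when a suitable nef line bundle is at hand. Zaal~\cite{Z} and Choi~\cite{Ch} have used it in this way to construct complete subvarieties of $M_{g,n}$.

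For a smooth surface the situation is classical. Condition (\ref{eq.finite}) means that $D$ is negative definite. Over $\Fp$, Artin \cite[Theorem 2.9]{A} showed that $D$ can then be contracted to finitely many points of a projective surface. This is the two-dimensional case of our theorem. Over $\CC$ there is Hironaka's example \cite[V.5.7.3]{H3}. Blow up ten points of a smooth plane cubic which, together with the hyperplane class, are linearly independent in the Picard group of the cubic. The strict transform $D$ has $D^2=-1$, yet every curve meets it. The same example works over any uncountable algebraically closed field of characteristic $p$.

In higher dimension $D$ need not be contractible, and the section rings of $U$ need not be finitely generated. What is available is Fujita approximation, together with the orthogonality estimate of~\cite{BDPP}. These give nef classes $P_m$ on a sequence of blow-ups of $X$ such that
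\begin{equation}\label{eq.approx}
D\cdot P_m^{n-1}\longrightarrow0 .
\end{equation}
So there are moving curves which meet $D$ in few points compared with their degree. The difficulty is to pass from few points to none. Each blow-up creates new boundary components, and (\ref{eq.approx}) controls their intersection numbers only on average.

We deal with this in two steps. In \S\ref{sec.polar} we show that the $P_m$ converge \emph{uniformly} along all boundary valuations. The technique is that of \cite{DEL} and \cite{BFJ}, with the Frobenius substitute for Nadel vanishing found in \cite{Kr} and \cite{M}. In \S\ref{sec.forms} we regard the intersection form as a Dirichlet form on the dual graph of the boundary, and derive inequalities of Hardy type whose constants do not depend on the graph. These are combined in \S\ref{sec.neg}, where the polarization $Q$ is obtained by mixing two approximations of very different accuracy. The complete curves are constructed in \S\ref{sec.crit}, and the applications occupy \S\S\ref{sec.cor}--\ref{sec.ci}.

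\section{Review of alterations and positivity}\label{sec.review}

We work over an algebraically closed field $k$. Varieties, and in particular curves, are integral. A curve satisfies (\ref{eq.finite}) exactly when it is complete, so from now on $U$ is a quasi-projective variety of dimension $n\ge2$. We use the same letter for a $\QQ$-Cartier divisor and its pull-backs. The first term in the following definition is borrowed from~\cite{BV}.

\begin{dfn}\label{dfn.pp}
We call $U$ \emph{pseudo-proper} if it satisfies (\ref{eq.finite}). A \emph{smooth model} of $U$ is a smooth projective variety $Y$ with an effective divisor $D$ and a proper, surjective, generically finite morphism $Y-D\to U$.
\end{dfn}

\begin{lem}\label{lem.alter}
If $(Y,D)$ is a smooth model of $U$, then $U$ is pseudo-proper if and only if $Y-D$ is.
\end{lem}

\textbf{Proof:} Let $\pi:Y-D\to U$ be the given map. Pull-back of sections is injective, which gives one direction. For the other, let $L$ be a line bundle on $Y-D$. Then $\pi_*L$ is coherent and torsion-free. Its dual becomes globally generated after an ample twist, so $\pi_*L$ embeds in a finite sum of line bundles on $U$.\bigskip

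Besides Bertini's theorems \cite[Th\'eor\`eme 6.3]{J} and the basic properties of multiplier ideals, we use the following results.

\begin{thm}[de Jong {\cite[Theorems 4.1 and 7.3]{dJ}}]\label{thm.dj}
Let $X$ be a projective variety and $Z\ne X$ a closed subset. There exist a smooth projective variety $Y$, a generically finite surjection $Y\to X$, and a finite group $\Gamma$ of automorphisms of $Y$ over $X$, such that the preimage of $Z$ is the support of a divisor and $k(Y)^\Gamma$ is purely inseparable over $k(X)$.
\end{thm}

In particular smooth models exist.

\begin{thm}[Keel {\cite[Theorem 0.2]{Ke}}]\label{thm.keel}
Let $M$ be a nef line bundle on a projective scheme over a field of positive characteristic. Let $\mathbb{E}(M)$ be the reduced closure of the union of the positive-dimensional subvarieties $Z$ with $M^{\dim Z}\cdot Z=0$. If the restriction of $M$ to $\mathbb{E}(M)$ is semi-ample, then $M$ is semi-ample.
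\end{thm}

Recall also that a numerically trivial line bundle on a projective scheme over $\Fp$ is torsion \cite[Lemma 2.16]{Ke}. Finally, for nef $\QQ$-divisors $P$ and $N$ on a projective $n$-fold we have Siu's inequality
\begin{equation}\label{eq.siu}
\vol(P-N)\ge P^n-nP^{n-1}\cdot N .
\end{equation}
(See \cite[Theorem 2.2.15]{L}, whose proof is valid in any characteristic.)

\section{The sheaves of polar parts}\label{sec.polar}

\subsection{Definition of $\Mm_m$ and $P_m$}\label{sec.def}

In this section $X$ is a smooth projective $n$-fold, $D\neq0$ is an effective divisor, and $U=X-D$ is pseudo-proper. Fix a very ample divisor $A$ such that $A+D$, $A-D$ and $A-K_X$ are globally generated. For $m\ge1$ put
\begin{equation*}
V_m=H^0(U,\Oo(mA)).
\end{equation*}
This is a finite-dimensional space of rational sections of $\Oo_X(mA)$. It therefore generates a coherent sheaf $\Mm_m\otimes\Oo_X(mA)$, where $\Mm_m$ is a fractional ideal. The ideal $\Mm_m$ is trivial on $U$. It contains $\Oo_X(mD)$, because $A+D$ is globally generated.

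Let $X_m\to X$ be the normalized blow-up of $\Mm_m$, which is an isomorphism over $U$. Define $\QQ$-Cartier divisors $G_m$ and $P_m$ on $X_m$ by
\begin{equation*}
\Mm_m\cdot\Oo_{X_m}=\Oo_{X_m}(mG_m),\qquad P_m=A+G_m .
\end{equation*}
Then $G_m\ge D$, the support of $G_m$ lies over $D$, and $mP_m$ is globally generated. In particular $P_m$ is nef. Inequalities between divisors on different $X_m$ are understood on a common normal birational model.

If $v$ is the order of vanishing along a prime divisor on such a model, the coefficient of $G_m$ along that divisor is
\begin{equation*}
g_m(v)=-\frac{v(\Mm_m)}{m}=\frac1m\max_{0\ne s\in V_m}\bigl(-v(s)\bigr).
\end{equation*}
Here $v(s)$ is computed in a local trivialization of $\Oo_X(mA)$.

\subsection{Uniform convergence of $G_m$}

\begin{lem}\label{lem.unif}
Let $c=n+2$. For all $l\ge1$ and $m>c$,
\begin{equation*}
\left(1-\frac cm\right)G_l\le G_m .
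\end{equation*}
\end{lem}

\textbf{Proof:} Put $r=m-c$ and fix $v$ as above. We claim that, for arbitrarily large integers $q$,
\begin{equation}\label{eq.root}
v(s)\ge q\,v(\Mm_m)\quad\text{for all nonzero } s\in V_{qr}.
\end{equation}

Suppose first that $k$ has characteristic $p$. Let $q=p^e$, and let $\Phi:X\to X$ be the $e$-th power of the absolute Frobenius. The sheaf $\Phi_*\Oo_X$ is locally free, with dual $\Phi_*\omega_X\otimes\omega_X^{-1}$. For large $e$ and $1\le i\le n$, Serre vanishing gives
\begin{equation*}
H^i\bigl(\Phi_*\omega_X\otimes\Oo((n+1-i)A)\bigr)=H^i\bigl(\omega_X(q(n+1-i)A)\bigr)=0 .
\end{equation*}
So $\Phi_*\omega_X\otimes\Oo((n+1)A)$ is $0$-regular, hence globally generated. Twisting by $A-K_X$, we see that $\mathcal{H}om(\Phi_*\Oo_X,\Oo_X(cA))$ is globally generated.

An element $s\in V_{qr}$ is a section over $U$ of $\Phi_*\Oo_X\otimes\Oo(rA)$. Each global homomorphism $\varphi:\Phi_*\Oo_X\to\Oo_X(cA)$ takes it to an element $\varphi(s)\in V_m$. Near the generic point of the center of $v$, trivialize $\Oo(A)$ and choose a basis $e_i$ of $\Phi_*\Oo_X$, with dual basis $\varphi_i$. The $\varphi_i$ are $\Oo_X$-linear combinations of global homomorphisms, so $\varphi_i(s)\in\Mm_m$. Now (\ref{eq.root}) follows from
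\begin{equation*}
s=\sum\nolimits_i\varphi_i(s)^q\,e_i .
\end{equation*}

Suppose next that $k$ has characteristic zero, and let $q$ be arbitrary. Choose an integer $t$ such that $E=\dv(s)+qtD$ is effective. Let $\Jj$ be the multiplier ideal of $E/q\equiv rA+tD$. By Nadel vanishing and regularity \cite[Proposition 9.4.26]{L}, the sheaf
\begin{equation*}
\Jj\otimes\Oo_X\bigl(K_X+(n+1)A+rA+tD\bigr)
\end{equation*}
is globally generated. Twisting by $A-K_X$ gives $\Jj\cdot\Oo_X(tD)\subseteq\Mm_m$. By subadditivity \cite[Theorem 9.5.20]{L} we have $\Oo_X(-E)\subseteq\Jj^q$. This proves (\ref{eq.root}) again.

Finally let $s\in V_l$ be nonzero, and write $qr=al+a'$ with $0\le a'<l$. Choose a global section $s'$ of $\Oo_X(a'A)$ with $v(s')=0$. Applying (\ref{eq.root}) to $s^as'$ gives $-a\,v(s)\le qm\,g_m(v)$. Divide by $q$ and let $q\to\infty$ to obtain $r\,g_l(v)\le m\,g_m(v)$.\bigskip

Fix a positive integer $b$ with $2G_{2c}\le bD$. Lemma~\ref{lem.unif} with $m=2c$ gives
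\begin{equation}\label{eq.bound}
D\le G_l\le bD\quad\text{for all } l\ge1 .
\end{equation}
Applying the lemma in both directions then gives
\begin{equation}\label{eq.cauchy}
-\frac{bc}{m}\,D\le G_l-G_m\le\frac{bc}{m}\,D\quad\text{for all } l\ge m>c .
\end{equation}

\subsection{Orthogonality of $P_m$ to the boundary}

The next lemma is the estimate of \cite{BDPP} in our setting.

\begin{lem}\label{lem.orth}
The numbers $\theta_m=D\cdot P_m^{n-1}\ge0$ tend to zero as $m\to\infty$.
\end{lem}

\textbf{Proof:} The divisors $P_m$, $A$ and $A+D$ are nef. The difference between $(b+1)A$ and any one of them is $\QQ$-linearly equivalent to an effective divisor. For example,
\begin{equation*}
(b+1)A-P_m=b(A-D)+(bD-G_m).
\end{equation*}
So all their mixed intersection numbers lie between $0$ and $(b+1)^nA^n$.

Let $0<t\le1$ be rational. Apply (\ref{eq.siu}) to $P_m+tD=(P_m+t(A+D))-tA$. We obtain a constant $C$, independent of $m$ and $t$, such that
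\begin{equation*}
\vol(P_m+tD)\ge P_m^n+nt\theta_m-Ct^2 .
\end{equation*}
On the other hand, let $m>c$ and let $l$ be sufficiently divisible. A section of $l(P_m+tD)$ restricts to an element of $V_l$. By Lemma~\ref{lem.unif} it is therefore a section of $l(A+(1-c/m)^{-1}G_m)$. Hence
\begin{equation*}
\vol(P_m+tD)\le(1-c/m)^{-n}P_m^n .
\end{equation*}
It follows that $\limsup\theta_m\le Ct/n$, and $t$ is arbitrary.

\section{Quadratic forms on the boundary}\label{sec.forms}

\subsection{Definition of $\|f\|_T$}

In this section $Y$ is any smooth projective $n$-fold, and
\begin{equation*}
D=\sum\nolimits_{j\in J}d_jD_j,\qquad d_j>0,
\end{equation*}
is a divisor with distinct prime components $D_j$. We are also given a divisor $A$ such that $A+D$ and $A-D$ are nef.

By a \emph{nef monomial} we mean a product of nef $\QQ$-divisors. We write $R\preceq R'$ if $R'-R$ is a non-negative combination of nef monomials. For a function $f:J\to\RR$ and a class $R$ of codimension $n-1$, put
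\begin{equation*}
fD=\sum\nolimits_jf_jd_jD_j,\qquad\int f\,R=\sum\nolimits_jf_jd_j\,(D_j\cdot R).
\end{equation*}
Throughout, $T$ denotes a nef monomial of degree $n-2$, so that $T=1$ if $n=2$. Since $D_i\cdot D_j\cdot T\ge0$ for $i\ne j$, the quadratic forms
\begin{equation*}
\Ee_T(f)=\sum_{i<j}d_id_j(f_i-f_j)^2\,(D_i\cdot D_j\cdot T),\qquad
\|f\|_T^2=\Ee_T(f)+\int f^2AT
\end{equation*}
are non-negative. They are linear in $T$, hence increasing with respect to $\preceq$.

Let $w:J\to\RR$ be positive. Expanding both sides, as in the usual proof of Zariski's lemma, gives
\begin{equation}\label{eq.zar}
\int\frac{f^2}{w}\,(wD)T-(fD)^2\cdot T
=\sum_{i<j}d_id_jw_iw_j\left(\frac{f_i}{w_i}-\frac{f_j}{w_j}\right)^2(D_i\cdot D_j\cdot T)\ge0 .
\end{equation}
For $w=1$ this reads $(fD)^2\cdot T=\int f^2DT-\Ee_T(f)$. Since $A\pm D$ are nef, we obtain
\begin{equation}\label{eq.two}
-\|f\|_T^2\le(fD)^2\cdot T\le2\int f^2AT-\|f\|_T^2 .
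\end{equation}

\subsection{Inequalities of Hardy type}

The following argument imitates the classical proof of Hardy's inequality from a positive supersolution.

\begin{lem}\label{lem.hardy}
Let $N$ and $N'$ be nef $\QQ$-divisors, and let $0<\alpha\le w\le\beta$. Suppose that $N'-N-wD$ is numerically the sum of a nef divisor and an effective divisor containing no $D_j$. Then
\begin{equation*}
\int f^2NT\le\beta\,\|f\|_T^2+\frac\beta\alpha\int f^2N'T .
\end{equation*}
\end{lem}

\textbf{Proof:} By hypothesis $(N'-N-wD)\cdot D_j\cdot T\ge0$ for all $j$. So (\ref{eq.zar}) and (\ref{eq.two}) give
\begin{equation*}
\frac1\alpha\int f^2N'T-\frac1\beta\int f^2NT\ge\int\frac{f^2}{w}(N'-N)T\ge\int\frac{f^2}{w}(wD)T\ge-\|f\|_T^2 .
\end{equation*}

\begin{cor}\label{cor.hardy}
The following hold for all $f$ and $T$.
\begin{enumerate}
\item[i)] If $P=A+G$ is nef and $D\le G\le bD$, then
\begin{equation*}
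\int f^2PT\le\kappa\,\|f\|_T^2,\qquad\kappa=b(b+3).
\end{equation*}
\item[ii)] If $P$ and $P'$ are nef and $-\eta D\le P'-P\le\eta D$ for a rational $\eta>0$, then
\begin{equation*}
\int f^2PT\le9\eta\,\|f\|_T^2+3\int f^2P'T .
\end{equation*}
\item[iii)] If $A$ is big and $H$ is ample, there is a constant $\kappa_H$, independent of $f$ and $T$, such that
\begin{equation*}
\int f^2HT\le\kappa_H\|f\|_T^2 .
\end{equation*}
\end{enumerate}
\end{cor}

\textbf{Proof:} In each case we use Lemma~\ref{lem.hardy} and the inequality $\int f^2AT\le\|f\|_T^2$.

i) Take $N=P$, $N'=(b+2)A$ and $wD=(b+1)D-G$. Then $1\le w\le b$, and $N'-N-wD=(b+1)(A-D)$.

ii) Take $N=P$, $N'=P'+2\eta A$ and $wD=P'-P+2\eta D$. Then $\eta\le w\le3\eta$, and $N'-N-wD=2\eta(A-D)$.

iii) By Kodaira's lemma, $aA\equiv H+E+E'$ for some $a>0$, where $E$ and $E'$ are effective, $E$ is supported on $D$, and $E'$ contains no $D_j$. Take $N=H$, $N'=(a+1)A$ and $wD=D+E$. Then $N'-N-wD\equiv(A-D)+E'$.\bigskip

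Notice that the constants in i) and ii) do not depend on $Y$.

\section{Negativity of the boundary}\label{sec.neg}

The characteristic of $k$ is still arbitrary.

\begin{thm}\label{thm.neg}
A quasi-projective variety $U$ of dimension $n\ge2$ is pseudo-proper if and only if it has a smooth model $(Y,D)$ carrying an ample $\QQ$-divisor $Q$ such that the matrix
\begin{equation*}
\bigl(D_i\cdot D_j\cdot Q^{n-2}\bigr),
\end{equation*}
indexed by the components of $D$, is negative definite.
\end{thm}

\textbf{Proof:} Suppose that such a model exists. Every line bundle on $Y-D$ extends to a line bundle $L$ on $Y$. A nonzero section over $Y-D$ has divisor $E-W$, where $E$ and $W$ are effective without common components and $W$ is supported on $D$. From $E\cdot W\cdot Q^{n-2}\ge0$ we get
\begin{equation*}
-W^2\cdot Q^{n-2}\le L\cdot W\cdot Q^{n-2}.
\end{equation*}
The left side is a positive definite quadratic form in $W$ and the right side is linear. So $W$ is bounded, and $H^0(Y-D,L)$ is finite-dimensional. By Lemma~\ref{lem.alter}, $U$ is pseudo-proper.

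Conversely, let $U$ be pseudo-proper. There is nothing to prove if $U$ is complete. Otherwise, by Theorem~\ref{thm.dj} and Lemma~\ref{lem.alter}, we may assume that we are in the situation of \S\ref{sec.def}.\medskip

\emph{Step 1: The choice of $Y$ and $Q$.} Let $b$ and $c$ be as in \S\ref{sec.polar}, and put $\kappa=b(b+3)$ and $\gamma=1/(10b)$. We make four choices, in the following order. First choose a rational number $0<\delta\le1$ with
\begin{equation}\label{eq.c1}
(n-1)\kappa\delta\le\gamma .
\end{equation}
Second, choose $m>c$ so large that $\eta=bc/m$ satisfies
\begin{equation}\label{eq.c2}
3^{n+1}\eta\,\delta^{2-n}\le\gamma .
\end{equation}
Consider the finitely many numbers $\ord_Z(D)\,(Z\cdot P_m^{n-1})$, where $Z$ runs over the prime divisors of $X_m$ lying over $D$. Let $\mu$ be the smallest positive one, or let $\mu=1$ if all vanish. Third, using Lemma~\ref{lem.orth}, choose $l\ge m$ with
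\begin{equation}\label{eq.c3}
2\kappa\,\delta^{2-n}\theta_l\le\gamma\mu .
\end{equation}

Apply Theorem~\ref{thm.dj} to a projective birational model of $X$ dominating $X_l$ and $X_m$. We obtain a smooth variety $Y$ with an action of a finite group $\Gamma$. Let $d$ be the degree of $Y\to X$, and write $D=\sum_{j\in J}d_jD_j$ on $Y$. Then $(Y,D)$ is a smooth model of $U$. On $Y$ the divisors $A\pm D$ are nef and $A$ is big, so \S\ref{sec.forms} applies. Let $H$ be a $\Gamma$-invariant ample divisor on $Y$. Fourth, choose a rational $\varepsilon>0$ with
\begin{equation}\label{eq.c4}
(n-1)\kappa_H\,\varepsilon\le\gamma .
\end{equation}
We put
\begin{equation*}
P=P_l,\qquad P'=P_m,\qquad Q=P+\delta P'+\varepsilon H,\qquad T=Q^{n-2}.
\end{equation*}
The divisor $Q$ is ample and $\Gamma$-invariant.\medskip

\emph{Step 2: A lower bound.} Suppose that the form $f\mapsto(fD)^2\cdot T$ on $\RR^J$ is not negative definite, so that the largest eigenvalue of its matrix is non-negative. The off-diagonal entries are non-negative. Hence replacing $f$ by $|f|$ does not decrease the form, and the largest eigenvalue has a non-negative eigenvector. The sum of the $\Gamma$-translates of this vector is again an eigenvector. We thus have a $\Gamma$-invariant function $f$ with
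\begin{equation*}
f\ge0,\qquad f\ne0,\qquad(fD)^2\cdot T\ge0 .
\end{equation*}
Since $H$ and $Q$ are ample, $\int f^2HT>0$. So $\|f\|_T>0$ by Corollary~\ref{cor.hardy}(iii).

Apply (\ref{eq.zar}) with $wD=G_l=P-A$. By (\ref{eq.bound}) we have $1\le w\le b$, and so
\begin{equation*}
0\le\int\frac{f^2}{w}(P-A)T\le\int f^2PT-\frac1b\int f^2AT .
\end{equation*}
Together with the second inequality in (\ref{eq.two}), this gives
\begin{equation}\label{eq.lower}
\|f\|_T^2\le2\int f^2AT\le2b\int f^2PT .
\end{equation}
\smallskip

\emph{Step 3: The components seen by $P'$.} Let $\tau$ be the maximum of $f_j$ over those $j$ with $D_j\cdot P'^{\,n-1}>0$, or let $\tau=0$ if there are none. We claim that
\begin{equation}\label{eq.mass}
d\,\mu\,\tau^2\le\int f^2P'^{\,n-1}.
\end{equation}
Indeed, a component at which the maximum is attained maps onto a prime divisor $Z\subset X_m$ with $Z\cdot P_m^{n-1}>0$. Each component $D_j$ mapping onto $Z$ defines an extension to $k(Y)$ of the valuation $\ord_Z$. This valuation has only one extension to the purely inseparable extension $k(Y)^\Gamma$ of $k(X)$. So $\Gamma$ permutes these components transitively, and $f$ equals $\tau$ on all of them. By the projection formula their contribution to the right side of (\ref{eq.mass}) is $\tau^2d\,\ord_Z(D)\,(Z\cdot P_m^{n-1})$. This proves the claim.

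By Corollary~\ref{cor.hardy}(i), and because $\delta^{n-2}P'^{\,n-2}\preceq T$, the right side of (\ref{eq.mass}) is at most $\kappa\,\delta^{2-n}\|f\|_T^2$. On $Y$ we have $D\cdot P^{n-1}=d\,\theta_l$. So (\ref{eq.c3}) gives
\begin{equation}\label{eq.const}
2\int\tau^2P^{n-1}=2\tau^2d\,\theta_l\le\gamma\|f\|_T^2 .
\end{equation}
\smallskip

\emph{Step 4: The remaining components.} Put $h=\max(f-\tau,0)$. Then $0\le h\le f$ and $|h_i-h_j|\le|f_i-f_j|$, so $\|h\|_T\le\|f\|_T$. Let
\begin{equation*}
I_i=\int h^2P^{n-1-i}P'^{\,i},\qquad0\le i\le n-1 .
\end{equation*}
By the definition of $\tau$ we have $I_{n-1}=0$. For $i\le n-2$, (\ref{eq.cauchy}) allows us to apply Corollary~\ref{cor.hardy}(ii) with the monomial $P^{n-2-i}P'^{\,i}\preceq\delta^{2-n}T$. We get
\begin{equation*}
I_i\le9\eta\,\delta^{2-n}\|f\|_T^2+3I_{i+1}.
\end{equation*}
Iterating and using (\ref{eq.c2}), we find
\begin{equation}\label{eq.tail}
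2\int h^2P^{n-1}=2I_0\le9(3^{n-1}-1)\,\eta\,\delta^{2-n}\|f\|_T^2\le\gamma\|f\|_T^2 .
\end{equation}
\smallskip

\emph{Step 5: Conclusion.} Since $f^2\le2\tau^2+2h^2$, (\ref{eq.const}) and (\ref{eq.tail}) give
\begin{equation*}
\int f^2P^{n-1}\le2\gamma\|f\|_T^2 .
\end{equation*}
From $Q^{n-1}-P^{n-1}=(Q-P)\sum_{i=0}^{n-2}P^iQ^{n-2-i}$ we have
\begin{equation*}
PT\preceq Q^{n-1}\preceq P^{n-1}+(n-1)(\delta P'+\varepsilon H)T .
\end{equation*}
So Corollary~\ref{cor.hardy}(i) and (iii), with (\ref{eq.c1}) and (\ref{eq.c4}), give $\int f^2PT\le4\gamma\|f\|_T^2$. Substituting in (\ref{eq.lower}), we obtain
\begin{equation*}
\|f\|_T^2\le8b\gamma\,\|f\|_T^2=\tfrac45\|f\|_T^2 .
\end{equation*}
This contradicts $\|f\|_T>0$, and Theorem~\ref{thm.neg} is proved.

\section{The connectedness criterion}\label{sec.crit}

We now take $k=\Fp$. By Theorem~\ref{thm.neg}, the boundary cuts out a negative definite curve on a general complete intersection surface in $Y$. To reach points defined over a larger field, we move the surface while keeping its intersection with the boundary fixed. Keel's criterion depends only on that intersection.

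\begin{thm}\label{thm.main}
For a quasi-projective variety $U$ of dimension $n\ge2$ over $k=\Fp$, the following are equivalent.
\begin{enumerate}
\item[i)] $U$ is pseudo-proper.
\item[ii)] For every algebraically closed field $K\supseteq k$, every finite subset of $U(K)$ lies on a complete irreducible curve in $U_K$.
\item[iii)] For some algebraically closed field $K$ of transcendence degree at least $n$ over $k$, any two points of $U(K)$ lie on a complete irreducible curve in $U_K$.
\end{enumerate}
\end{thm}

\textbf{Proof:} Clearly ii) implies iii). Assume iii), and let $L$ be a line bundle on $U$. Choose $x\in U(k)$, and choose $y\in U(K)$ lying over the generic point of $U$. Let $C$ be a complete curve through $x$ and $y$, and let $e$ be a positive integer greater than $L\cdot C$. If $s\in H^0(U,L)$ lies in $\mathfrak{m}_x^eL$, then its pull-back to the normalization of $C$ is zero. So $s(y)=0$, and hence $s=0$. Thus $H^0(U,L)$ injects into $L/\mathfrak{m}_x^eL$, which proves i).

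Now assume i), and let $(Y,D)$ and $Q$ be given by Theorem~\ref{thm.neg}. We may suppose that the given subset of $U(K)$ has at least two points. Lift it to a finite set $\Sigma\subset(Y-D)(K)$. It suffices to find a curve in $Y_K$ which contains $\Sigma$ and misses $D$. If $D=0$ this follows from Bertini's theorem, so assume $D\ne0$.

We first construct a surface. Let $L=rQ$, with $r$ large and divisible. Then $L$ is very ample, the group $H^1(Y_K,\Ii_\Sigma(L-D))$ vanishes, and the sections of $\Ii_\Sigma(L-D)$ embed $Y_K-\Sigma$ in projective space. Choose general sections
\begin{equation*}
s_1,\ldots,s_{n-2}\in H^0(Y,L),
\end{equation*}
defined over $k$. They cut out on each $D_j$ an integral curve $B_j$. Let $B$ be the union of the $B_j$, with its reduced structure. Consider the spaces
\begin{equation*}
\Lambda_i=\bigl\{\sigma\in H^0(Y_K,\Ii_\Sigma(L)):\ \sigma|_D\in K\cdot s_i|_D\bigr\}.
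\end{equation*}
By the vanishing of $H^1$, a general $\sigma_i\in\Lambda_i$ restricts on $D$ to a nonzero multiple of $s_i$. Let $S\subseteq Y_K$ be the common zero scheme of general $\sigma_1,\ldots,\sigma_{n-2}$. (If $n=2$, then $S=Y_K$.) We have
\begin{equation*}
\Sigma\subset S,\qquad S\cap D_j=(B_j)_K .
\end{equation*}
Each $\Lambda_i$ contains $H^0(Y_K,\Ii_\Sigma(L-D))$, and so embeds the complement of $D\cup\Sigma$. By Bertini's theorem, $S-(D\cup\Sigma)$ is a smooth irreducible surface. Every component of $S$ has dimension at least two, so none lies in $D\cup\Sigma$. Thus $S$ is an irreducible, generically reduced complete intersection, hence an integral surface.

Next we contract its boundary. By negative definiteness there is a $\QQ$-divisor $W$ supported on $D$ such that $M=Q+W$ satisfies
\begin{equation*}
M\cdot D_j\cdot Q^{n-2}=0\quad\text{for all } j .
\end{equation*}
This divisor is effective. Indeed, write $W=W^+-W^-$ with $W^\pm$ effective and without common components. If $W^-\ne0$, then
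\begin{equation*}
0=M\cdot W^-\cdot Q^{n-2}\ge-(W^-)^2\cdot Q^{n-2}>0,
\end{equation*}
which is absurd. It follows that $M$ has degree zero on each $B_j$ and positive degree on every other curve in $S$. Moreover $M^2\cdot S=M\cdot Q\cdot S>0$. So, after clearing denominators, $M|_S$ is a nef line bundle with
\begin{equation*}
\mathbb{E}(M|_S)=B_K .
\end{equation*}
Both $B$ and $M$ are defined over $\Fp$, and $M|_B$ is numerically trivial. Hence $M|_B$ is torsion. By Theorem~\ref{thm.keel}, $M|_S$ is semi-ample.

Let $\phi:S\to\bar S$ be the associated morphism onto a projective surface, with $\phi_*\Oo_S=\Oo_{\bar S}$. Its fibers are connected, and it contracts exactly the components of $B_K$. So it identifies $S-D$ with the complement of a finite set $Z\subset\bar S$. A general hypersurface section of $\bar S$ of large degree through $\phi(\Sigma)$ is irreducible and misses $Z$. Its preimage in $S$ is the curve we want.

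\section{First consequences}\label{sec.cor}

Let us say that a variety over $\Fp$ is \emph{curve-connected} if it satisfies condition ii) of Theorem~\ref{thm.main}. For an irreducible boundary, this can be deduced from the normal bundle alone.

\begin{cor}\label{cor.normal}
Let $X$ be a smooth projective variety over $\Fp$, let $A$ be ample, and let $D$ be a prime divisor. Suppose that, for some $\varepsilon>0$, the curves $B\subseteq D$ with $(D+\varepsilon A)\cdot B\le0$ have Zariski dense union in $D$. Then $X-D$ is curve-connected.
\end{cor}

\textbf{Proof:} Let $L$ be a line bundle on $X$, and choose $a$ such that $aA-L$ is nef. A section of $L$ over $X-D$ with a pole of exact order $m>0$ gives a nonzero section of $(L+mD)|_D$. This is nonzero on one of the curves $B$, so
\begin{equation*}
0\le(L+mD)\cdot B\le(a-m\varepsilon)\,A\cdot B .
\end{equation*}
Hence $m\le a/\varepsilon$, and $X-D$ is pseudo-proper. Now apply Theorem~\ref{thm.main}.\bigskip

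Hartshorne conjectured that some multiple of a smooth subvariety with ample normal bundle moves in a large family \cite[III.4.4]{H2}. This is false for surfaces~\cite{FL}. For a curve it predicts that every Zariski neighborhood is covered by complete curves. We can confirm this prediction over $\Fp$, although we do not show that our curves specialize to a multiple of the given one.

\begin{cor}\label{cor.ample}
Let $U$ be a smooth quasi-projective variety over $\Fp$ which contains a smooth complete curve $C\neq U$ with ample normal bundle $N$. Then $U$ is curve-connected.
\end{cor}

\textbf{Proof:} That $U$ is pseudo-proper is Hartshorne's finiteness argument. The order of vanishing along $C$ gives a separated filtration of $H^0(U,L)$, whose graded pieces embed in $H^0(C,L\otimes\mathrm{Sym}^rN^*)$. Fix $x\in C$. An ample bundle on a smooth curve is $p$-ample \cite[Proposition 7.3]{H1}, so $(\Phi^*N)(-x)$ is globally generated for some power $\Phi$ of Frobenius. Then $\Phi^*(L\otimes\mathrm{Sym}^rN^*)$ is a subbundle of a sum of copies of $(\Phi^*L|_C)(-rx)$. So the graded pieces vanish for large $r$, and Theorem~\ref{thm.main} applies.\bigskip

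In characteristic zero the criterion takes the following form.

\begin{cor}\label{cor.red}
Let $U$ be a complex quasi-projective variety, with a model over a finitely generated ring $R\subset\CC$. Then $U$ is pseudo-proper if and only if there is a nonzero $a\in R$ such that the reduction of $U$ along every homomorphism $R[1/a]\to\Fp$, for every $p$, is curve-connected.
\end{cor}

\textbf{Proof:} By Chevalley's theorem we are free to enlarge $R$. If $U$ is pseudo-proper, spread out the data $Y$, $D_j$, $Q$ of Theorem~\ref{thm.neg} over $R$. After inverting an element, every reduction is a smooth model with an ample class and the same intersection matrix. Theorems~\ref{thm.neg} and~\ref{thm.main} then apply to it.

Conversely, write $U=X-D$ with $X$ projective and $D$ an effective Cartier divisor, and let $L$ be ample on $X$. We may assume that these spread out with $X$ and $D$ flat over $R$, and that some reduction $U_s=X_s-D_s$ is curve-connected, with $X_s$ integral. By semicontinuity and Theorem~\ref{thm.main},
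\begin{equation*}
h^0(X,rL+mD)\le h^0(X_s,rL+mD)\le h^0(U_s,rL)<\infty
\end{equation*}
for all $r$ and $m$. So $H^0(U,rL)$ is finite-dimensional. Every line bundle on $U$ embeds in a power of $L$, so $U$ is pseudo-proper.

\section{Complete families of complete intersections}\label{sec.ci}

The notation of this section is independent of that of \S\S\ref{sec.polar}--\ref{sec.crit}. Let $k=\Fp$, and let $R_d$ be the space of forms of degree $d$ in the coordinates $w,z_1,z_2,z_3$ of $\PP^3$. Following~\cite{B1}, let $\bar\Hh$ be the space of pairs
\begin{equation*}
[F]\in\PP(R_2),\qquad[G]\in\PP(R_3/FR_1),
\end{equation*}
where $\PP$ denotes the space of lines. It is a $\PP^{15}$-bundle over $\PP^9$. Its Picard group has a basis $h,\xi$, where $\Oo(-h)$ and $\Oo(-\xi)$ are the tautological line bundles spanned by $F$ and by $G$.

Let $\Delta\subset\bar\Hh$ be the locus where $dF$ and $dG$ are dependent at some common zero of $F$ and $G$. Then $\Hh=\bar\Hh-\Delta$ is the Hilbert scheme of smooth complete intersections of type $(2,3)$, that is, of smooth canonical curves of genus $4$. By the computation in the Appendix, $\Delta$ is a prime divisor and
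\begin{equation}\label{eq.disc}
\Delta\equiv\nu\,(33h+34\xi)\quad\text{for some }\nu>0 .
\end{equation}
It is also shown there that a dense subset of $\Delta$ consists of projective transforms of pairs
\begin{equation}\label{eq.nf}
F=w\ell+q,\qquad G=wq'+c
\end{equation}
of the following kind. The forms $\ell,q,q',c$ involve only $z_1,z_2,z_3$ and have degrees $1,2,2,3$. The quartic
\begin{equation}\label{eq.quartic}
f=qq'-\ell c
\end{equation}
defines a smooth plane curve $C$, which meets the line $\ell=0$ in four distinct points.

Geometrically, the curve $F=G=0$ is obtained from $C$ by identifying two points. We will move these two points while keeping $C$ fixed.

\begin{lem}\label{lem.curves}
Every point of the form (\ref{eq.nf}) lies in the image of a morphism $\psi:B\to\Delta$, where $B$ is a smooth complete curve and
\begin{equation*}
\deg\psi^*h=-\deg\psi^*\xi>0 .
\end{equation*}
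\end{lem}

\textbf{Proof:} Let $x_0,y_0\in C$ be the two zeros of $\ell$ and $q'$. On $C$, the quotient
\begin{equation*}
\omega_0=-q/\ell=-c/q'
\end{equation*}
is a rational section of $\Oo_C(1)$. It has simple poles at $x_0$ and $y_0$ and no others. Fix the isomorphism $\Oo_C(1)\cong K_C$ for which its residue at $x_0$ is $1$.

The diagonal of $C\times C$ has self-intersection $-4$. By Theorems~\ref{thm.neg} and~\ref{thm.main}, some complete curve through $(x_0,y_0)$ misses it. Normalizing, we get a smooth complete curve $B$, a point $b_0\in B$, and a nonconstant map $(x,y):B\to C\times C$ which takes $b_0$ to $(x_0,y_0)$ and has $x(b)\ne y(b)$ for all $b$.

The spaces $H^0(C,K_C+x(b)+y(b))$ form a vector bundle $\Vv$ of rank four on $B$. The residue at $x(b)$ gives an exact sequence
\begin{equation}\label{eq.res}
0\longrightarrow H^0(C,K_C)\otimes\Oo_B\longrightarrow\Vv\longrightarrow\Oo_B\longrightarrow0 .
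\end{equation}
Multiplication by $p$ on the Jacobian $J_B$ induces zero on $H^1(J_B,\Oo)\cong H^1(B,\Oo)$. Replace $B$ by the normalization of a component of its preimage under this map, and $b_0$ by a point above it. Then (\ref{eq.res}) splits. So $\Vv$ has a global section $\omega$ whose residue at $x(b)$ is $1$ for all $b$. Adding an element of $H^0(C,K_C)$, we arrange that $\omega(b_0)=\omega_0$.

We now keep $f$ fixed and let $\ell,q,q',c$ vary with $b$. Let $\Ll$ be the line bundle on $B$ of linear forms in $z_1,z_2,z_3$ vanishing at $x(b)$ and $y(b)$. The line through these two points is not constant, so $\deg\Ll<0$. Locally on $B$ choose a generator $\ell$ of $\Ll$. Choose also a family $q'$ of quadratic forms which vanishes at $x(b)$ and $y(b)$ and is nowhere divisible by $\ell$. Then $-\omega\ell$ and $-\omega q'$ are families of regular sections of $\Oo_C(2)$ and $\Oo_C(3)$. They are the restrictions of unique families of forms $q$ and $c$.

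The form $qq'-\ell c$ vanishes on $C$, so it equals $\lambda f$ for a regular function $\lambda$. If $\lambda(b)=0$, then $\ell$ divides $q$ at $b$, and $\omega(b)$ has no poles. This is impossible, so $\lambda$ is a unit. Dividing $q'$ and $c$ by $\lambda$, we arrange that (\ref{eq.quartic}) holds. Define $F$ and $G$ by the formulas (\ref{eq.nf}). Since $q'F-\ell G=f$ is irreducible, $F$ never divides $G$. Since $F$ vanishes at $(1:0:0:0)$ and $G$ is singular there, we have locally defined a morphism to $\Delta$.

Any other local choice has the form $\tilde\ell=u\ell$ and $\tilde q'=u'q'+a\ell$, where $u,u'$ are units and $a$ is a family of linear forms. It gives $\tilde q=uq$ and $\tilde c=u'c+aq$, and (\ref{eq.quartic}) forces $uu'=1$. Hence
\begin{equation*}
\tilde F=uF,\qquad\tilde G=u^{-1}G+aF .
\end{equation*}
So the local maps glue to a morphism $\psi:B\to\Delta$ with
\begin{equation*}
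\psi^*\Oo(-h)\cong\Ll,\qquad\psi^*\Oo(-\xi)\cong\Ll^{-1}.
\end{equation*}
Since $\omega(b_0)=\omega_0$, the point $\psi(b_0)$ is the one we started with.\bigskip

\begin{thm}\label{thm.ci}
Let $K$ be an algebraically closed field of positive characteristic. Let $C_1,\ldots,C_r\subset\PP^3_K$ be smooth complete intersections of a quadric and a cubic. Then there exist a smooth connected projective curve $B$ over $K$ and a closed subscheme
\begin{equation*}
\mathcal{C}\subset\PP^3_K\times B,
\end{equation*}
smooth over $B$, such that every fiber is a complete intersection of a quadric and a cubic, and every $C_i$ is a fiber.
\end{thm}

\textbf{Proof:} The curves $\psi(B)$ of Lemma~\ref{lem.curves} and their projective transforms are dense in $\Delta$. Their numerical classes in $\bar\Hh$ lie on a single ray. By (\ref{eq.disc}),
\begin{equation*}
\deg\psi^*\Delta=\nu\,(33-34)\deg\psi^*h<0 .
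\end{equation*}
So Corollary~\ref{cor.normal} applies, and $\Hh$ is curve-connected. Take a complete curve in $\Hh_K$ through the points $[C_i]$, and pull back the universal family to its normalization.\bigskip

By Corollary~\ref{cor.red}, the Hilbert scheme $\Hh$ is pseudo-proper over $\CC$ as well. So Theorem~\ref{thm.neg} provides a smooth model of it with negative definite boundary. What we lack in characteristic zero is the semi-ampleness of $M|_S$ in \S\ref{sec.crit}, and Hironaka's example shows that this cannot follow from numerical information alone. We do not know whether Theorem~\ref{thm.ci} holds over $\CC$.

\appendix

\section{The discriminant in coordinates}\label{sec.app}

Formula (\ref{eq.disc}) is a special case of~\cite{B3}. We include the computation, which is valid in every characteristic.

Let $\Pi=\PP(R_2)\times\PP(R_3)$. Let $I\subset\PP^3\times\Pi$ be the locus of triples $(o,F,G)$ such that $F(o)=G(o)=0$ and $dF,dG$ are dependent at $o$. For $o=(1:0:0:0)$ write
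\begin{equation*}
F=F_0w^2+F_1w+F_2,\qquad G=G_0w^3+G_1w^2+G_2w+G_3,
\end{equation*}
with $F_i$ and $G_i$ of degree $i$ in $z_1,z_2,z_3$. The fiber of $I$ over $o$ is given by
\begin{equation*}
F_0=G_0=0,\qquad F_1\wedge G_1=0 .
\end{equation*}
The $2\times2$ minors of a generic $2\times3$ matrix define an integral scheme of codimension two. So $I$ is integral of codimension four.

Let $t,h,\xi$ be the hyperplane classes of the three factors, and put $u=2t+h$ and $v=3t+\xi$. Inside the smooth variety $F(o)=G(o)=0$, whose class is $uv$, the scheme $I$ is the degeneracy locus of
\begin{equation*}
(dF,dG):\Oo(-u)\oplus\Oo(-v)\longrightarrow\Omega^1_{\PP^3}.
\end{equation*}
By the Porteous formula \cite[Theorem 14.4]{F},
\begin{equation*}
[I]=uv\left[\frac{(1-t)^4}{(1-u)(1-v)}\right]_2=uv\,\bigl(6t^2-4t(u+v)+u^2+uv+v^2\bigr).
\end{equation*}
Modulo terms of degree at least two in $h$ and $\xi$, this equals
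\begin{equation*}
\bigl(6t^2+t(3h+2\xi)\bigr)\bigl(5t^2+t(3h+4\xi)\bigr).
\end{equation*}
The push-forward of $[I]$ to $\Pi$ is the coefficient of $t^3$, namely $33h+34\xi$. Since this is nonzero, the image of $I$ is a prime divisor whose class is a positive rational multiple of it. The locus in $\Pi$ where $F$ divides $G$ has codimension $16$. Its complement is an affine bundle over $\bar\Hh$, compatibly with the classes $h$ and $\xi$, and there the image of $I$ is the preimage of $\Delta$. This proves (\ref{eq.disc}).

At a general point of $I$ we have $dF(o)\ne0$. Move $o$ to $(1:0:0:0)$, and subtract a multiple of $wF$ from $G$ to make $G_1=0$. The pair then has the shape (\ref{eq.nf}). So the projective transforms of such pairs are dense in $\Delta$, and this remains true if we restrict $(\ell,q,q',c)$ to any non-empty open set. The conditions imposed after (\ref{eq.quartic}) are open. To see that they can be satisfied, take a smooth quartic $f$ and a line $\ell$ transverse to it, and factor the restriction of $f$ to the line as a product of two quadratic forms.

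\end{document}
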